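\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Pin}{{\mathrm{Pin}^+}}
\newcommand{\Spin}{{\mathrm{Spin}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\parthead}[1]{\vspace{0.5cm}\begin{center}\large\textbf{#1}\end{center}}

\begin{document}

\title[Birkhoff sections of minimal genus]{Birkhoff sections of minimal genus for transitive Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

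\begin{abstract}
We show that every transitive Anosov flow on a closed $3$-manifold, with no orientability assumption, admits an orientable Birkhoff section of genus at most three, and that this bound is optimal. More precisely, these flows fall into exactly eight almost equivalence classes, and we find the minimal genus in each class. When the stable and unstable foliations are orientable, we obtain a genus one section that is embedded, which is a strong form of a conjecture of Fried and Ghys. The proof converts twisted spin bordisms into sequences of horizontal Goodman surgeries.
\end{abstract}

\maketitle

\section{Introduction}

A \textbf{Birkhoff section} of a flow on a closed connected $3$-manifold $M$ is a compact connected surface whose boundary covers closed orbits, whose interior is embedded and transverse to the flow, and which meets every orbit segment of some fixed length. It is \textbf{embedded} if its boundary is embedded too, in which case it is a fiber or a page of an open book. Whenever we speak of the genus of a section, the section is understood to be orientable, although $M$ need not be.

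Fried \cite{Fri83} proved that every transitive Anosov flow has a Birkhoff section, and asked whether the genus can always be one. The question is usually posed in the following restricted form.

\begin{conj}[Fried, Ghys] \label{conj:FG}
A transitive Anosov flow whose stable and unstable bundles $E^s$ and $E^u$ are orientable has a Birkhoff section of genus one.
\end{conj}

Our starting point is the following result.

\begin{thm}[Tsang \cite{Tsa24b}]
Conjecture \ref{conj:FG} holds for totally periodic flows, and for flows having a Birkhoff section with Penner type first return map.
\end{thm}

In this paper we answer Fried's question for every transitive Anosov flow. Two flows are \textbf{almost equivalent}, written $\phi_0\sim\phi_1$, if they become orbit equivalent once finitely many closed orbits are removed from each.

\begin{thm} \label{thm:eight}
Transitive Anosov flows on closed connected $3$-manifolds form exactly eight almost equivalence classes. The class of a flow is determined by which of $M,E^s,E^u$ are orientable, together with the minimal genus of a Birkhoff section. The possibilities are:
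\begin{center}
\begin{tabular}{lcc}
\toprule
Orientable & Number of classes & Minimal genus\\
\midrule
$M$, $E^s$ and $E^u$ & $1$ & $1$\\
only $M$ & $1$ & $0$\\
only $E^s$ & $2$ & $1$ or $3$\\
only $E^u$ & $2$ & $1$ or $3$\\
none & $2$ & $0$ or $1$\\
\bottomrule
\end{tabular}
\end{center}
A section of genus exactly one exists if and only if $M$ is orientable or the minimal genus is one.
\end{thm}

\begin{cor}
Every transitive Anosov flow on a closed $3$-manifold has a Birkhoff section of genus at most three. The bound cannot be lowered.
\end{cor}

The two classes in the third and fourth rows are told apart by an Arf invariant (Lemma \ref{lem:beta}). In the last row they are told apart by the parity of the genus of any one section (Lemma \ref{lem:parity}). The first row is Conjecture \ref{conj:FG}, and there we prove more.

\begin{thm} \label{thm:embedded}
A transitive Anosov flow with $E^s$ and $E^u$ orientable has an embedded Birkhoff section of genus one.
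\end{thm}

We do not address embeddedness in the other rows, nor the least complexity of a non-orientable section.

\subsection{Sketch of proof of Theorem \ref{thm:eight}}

We work with volume preserving flows that carry a cone field, which need not be invariant. If one cuts such a flow along many annuli tangent to the boundary of the cones and reglues by strong Dehn twists, it becomes Anosov. Adding one more annulus is a horizontal Goodman surgery, and this preserves the almost equivalence class (Theorem \ref{thm:twist}). We use this to show that the resulting class stays constant along homotopies of the flow and its cone field.

Homotopies and twists together realize every bordism of the splitting $TM=\R\oplus E^s\oplus E^u$. The relevant bordism groups have order at most two, which leaves at most eight classes. We then exhibit eight inequivalent examples.

\subsection{Sketch of proof of Theorem \ref{thm:embedded}}

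By Theorem \ref{thm:eight}, the flow comes from a toral automorphism by surgery on closed orbits. Deleting a rhombus from the torus gives a new genus one section, for which orbits have smaller periods. We repeat this until all surgeries take place at fixed points, and then until their coefficients are $\pm1$.

\subsection{Earlier work}

Minakawa and Dehornoy--Shannon \cite{DS19} proved that suspensions with orientable foliations are pairwise almost equivalent. Our rhombus move runs their construction, which uses Fried's pairs of pants, in reverse. Building on work of Dehornoy \cite{Deh26}, Tsang \cite{Tsa26} proved Conjecture \ref{conj:FG} for graph manifolds, and Parlak--Segerman \cite{PS26} gave computational evidence for it.

The closest general result is due to Barthelm\'e--Salmoiraghi--Tsang \cite{BST26}. They connect any transitive Anosov flow with orientable foliations to a suspension, using Goodman surgery and an additional operation called bicontact padding. Twists along curves of winding number zero are central to their argument, as they are to ours.

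For oriented manifolds, Theorem \ref{thm:twist} is due to Tsang \cite{Tsa24a}. We need it without orientability, so we give a proof. It borrows his idea of splicing closed orbits into the surgery curve until the curve is parallel to a closed orbit. Our good cone fields are the bicontact structures of \cite{Mit95,ET98}, and our null curves are the Legendrian-transverse curves of \cite{Sal25}.

\subsection{Outline of paper}

Part 1 consists of Sections \ref{sec:prelim} and \ref{sec:twist}, which set up cone fields and twisting. Part 2 proves Theorem \ref{thm:eight}: Section \ref{sec:homotopy} treats homotopies, Section \ref{sec:bordism} bordisms, and Section \ref{sec:eight} invariants and examples. Part 3 proves Theorem \ref{thm:embedded}.

\parthead{Part 1. Cone fields and surgery}

\section{Preliminaries} \label{sec:prelim}

\subsection{Birkhoff sections}

Let $\Gamma$ be a finite union of closed orbits of a flow with generator $X$. Let $M_\Gamma$ be the compact manifold obtained by replacing $\Gamma$ with its normal circle bundle. As usual, we identify Birkhoff sections bounded by part of $\Gamma$ with connected global cross-sections of the induced flow on $M_\Gamma$. We use the following standard facts.
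\begin{itemize}
\item[(B1)] A class in $H^1(M_\Gamma;\Z)$ is dual to a global cross-section if and only if its integrals over orbit segments of length $t$ are at least $at-b$, for some constants $a>0$ and $b$. It is then represented by a closed form $\theta$ with $\theta(X)>0$ \cite{Sch57,Fri82}.
\item[(B2)] A transitive Anosov flow has a Birkhoff section. The first return map of any section is pseudo-Anosov, and the number of prongs at a puncture is the intersection number of the boundary curve with the stable half-leaves \cite{Fri83}.
\item[(B3)] Two pseudo-Anosov maps of punctured surfaces are conjugate if some homeomorphism of their mapping tori matches the fiber classes \cite{FLP79}.
\end{itemize}
For non-orientable $M$, existence in (B2) also follows from the orientation cover, by adding a positive class to its image under the deck transformation and applying (B1).

After removing enough orbits, a section can be transferred across an almost equivalence. Hence almost equivalent flows have sections of the same genera. They also have the same \textbf{holonomy group} $G\le\{\pm1\}^2$, the image of $\pi_1(M)$ under the orientation characters of $E^s$ and $E^u$. The five subgroups give the five rows of Theorem \ref{thm:eight}.

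A pseudo-Anosov map of a closed surface, with $1$-prongs allowed, is of \textbf{Anosov type} if each singular orbit of its suspension has a solid torus neighborhood and at most two stable half-leaves. Capping off a Birkhoff section of an Anosov flow gives such a map, because on a Klein bottle in $\partial M_\Gamma$ the boundary of a fiber must be meridional.

\subsection{Framed flows}

\begin{defn}
A \textbf{framed flow} consists of a smooth nonsingular vector field $X$ preserving a smooth density, and a smooth field $C$ of closed double cones in $TM/X$. The two lines bounding a cone are its \textbf{null lines}. A null line is \textbf{good} at a point if, in flow box coordinates, it turns away from the cone with nonzero speed as one moves forward along the orbit. The framed flow is \textbf{good} if all its null lines are.
\end{defn}

A good framed flow preserves area on $TM/X$ and maps $C$ strictly into itself. By the cone criterion it is Anosov. Since it preserves volume, it is transitive, and so are its lifts to finite connected covers.

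Let $\widetilde M$ be the fourfold cover of $M$ whose points are the rays in the null lines. Fix a vector field $Y$ on $\widetilde M$ spanning the tautological ray modulo $X$. A \textbf{null path} is a solution of
\begin{equation} \label{eq:control}
\dot x=Y(x)+v(t)X(x)
\end{equation}
for some function $v$, or its projection to $M$. Concatenations of null paths and orbit segments, the latter run in either direction, are limits of null paths.

Where a null line is good, the implicit function theorem gives the \textbf{sliding principle}: a curve whose direction modulo $X$ is close to the line can be made null by sliding it slightly along the flow. In particular, null curves there persist under perturbations of the framed flow, and are generically embedded and disjoint. Also, any open subset of $\widetilde M$ on which the flow is good contains nonempty open sets $U^-,U^+$ such that every point of $U^-$ is joined to every point of $U^+$ by a null path in that subset. We call such a subset a \textbf{hub}.

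\subsection{Smooth models}

The next lemma is a variant of results of Shannon \cite{Sha20} and Asaoka \cite{Asa08}.

\begin{lemma} \label{lem:model}
The suspension of a map $f$ of Anosov type is almost equivalent to a good framed flow, which agrees with it outside arbitrarily small neighborhoods of the singular orbits. In particular, every transitive Anosov flow is almost equivalent to a good framed flow.
\end{lemma}

\begin{proof}
Take the return time to be the logarithm of the dilatation. Away from singular orbits there are local coordinates in which $X=\xi\partial_\xi-\eta\partial_\eta+\partial_t$. The cone field $|d\eta|\le|d\xi|$ on $\ker dt$ is globally defined and good.

Near a singular orbit with $k\in\{1,2\}$ stable half-leaves, write $(\xi,\eta)=r(\cos\vartheta,\sin\vartheta)$. Here $(\vartheta,t)$ is taken modulo a lattice with basis $(0,a),(k\pi,b)$, where $a>0$. Put $z=(t-b\vartheta/k\pi)/a\in\R/\Z$. The flow spans the kernel of
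\[
\omega=d\left(\tfrac12r^2\,d\vartheta+\xi\eta\,\zeta\right),\qquad \zeta=a\,dz+\frac b{k\pi}\,d\vartheta .
\]
Keep the coordinates $(r,\vartheta,z)$, but now let the coefficients $(a,b)$ of $\zeta$ vary slowly with $\log r$, until they equal $(2,k)$ for small $r$. Use the same cones on $\ker\zeta$. After rescaling $r$, each shell $r_1\le r\le2r_1$ is a small perturbation of one of a compact family of models with constant coefficients. So $\omega$ has no zeros and the cones are good. The final lattice contains $(2\pi,0)$, so the flow extends smoothly over a closed orbit at $r=0$.

The original fiber class is represented by a positive multiple of $\zeta$ plus a bounded multiple of $d\vartheta$. Since $\dot\vartheta$ is a negative multiple of $\sin2\vartheta$, the angle varies by at most $\pi/2$ during one passage through the neighborhood. If the modification is made at small enough radii, this bounded loss is outweighed by the time needed to reach them. So the class satisfies (B1), and by (B2) and (B3) the new return map is conjugate to $f$.
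\end{proof}

\section{Twisting along null annuli} \label{sec:twist}

\subsection{The surgery}

A \textbf{null annulus} is an embedded annulus $A$, transverse to the flow and fibered by closed null curves. Choose coordinates $(x,y)\in\R/\Z\times[-1,1]$ in which these curves are horizontal and the transverse area is a constant multiple of $dx\,dy$. After possibly reversing $y$, the cone is spanned by $\partial_x$ and $p\,\partial_x+\partial_y$ for some function $p$.

Let $\rho:[-1,1]\to\R$ be smooth, equal to $0$ near $-1$ and to an integer $n$ near $1$. The \textbf{twisted flow} $\phi_\rho$, on a manifold $M_\rho$, is obtained by cutting along $A$ and letting an orbit that arrives at $(x,y)$ depart from $(x+\rho(y),y)$. It preserves volume.

We will also allow $p$ to have different values $p_-$ and $p_+$ on the arrival and departure sides, provided they agree near $\partial A$.

\begin{lemma} \label{lem:glue}
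Suppose the cones are good on both sides of $A$, and fix a thin flow box around $A$. There is $\epsilon_0>0$ such that if
\begin{equation} \label{eq:glue}
p_-(x,y)+\rho'(y)\ge p_+(x+\rho(y),y)-\epsilon_0
\end{equation}
everywhere, then $\phi_\rho$ has a smooth good cone field in the box. It equals the old one near the boundary of the box.
\end{lemma}

\begin{proof}
By goodness, the cone at the bottom of the box arrives at $A$ inside $\{dx/dy\ge p_-+2\epsilon_0\}$ for some $\epsilon_0>0$. By \eqref{eq:glue} it then flows strictly into the cone at the top. So along each orbit segment the angles of the null lines can be interpolated strictly monotonically. These interpolations form a convex set, so a partition of unity finishes the proof.
\end{proof}

Call $\rho$ \textbf{$\kappa$-steep} if $n>0$ and $\rho'\ge\kappa\dist(\rho,\Z)$. When $p_-=p_+=p$ and $\kappa>\max|\partial_xp|$, this implies \eqref{eq:glue}. Sums of $\kappa$-steep functions are $\kappa$-steep. \textbf{Squeezing} $\rho$ affinely into a subinterval makes it steeper. By structural stability, deformations that preserve \eqref{eq:glue} do not change the orbit equivalence class of the twisted Anosov flow.

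\begin{thm} \label{thm:twist}
Let $A$ be a null annulus of a good framed flow $\phi$, and let $\rho$ be $\kappa$-steep with $\kappa>\max|\partial_xp|$. Then $\phi_\rho\sim\phi$.
\end{thm}

The proof occupies the rest of this section.

\subsection{Chords}

Let $c=\{y=0\}$, and let $\widetilde c\subset\widetilde M$ be its lift given by the ray $\partial_x$. We measure lengths in $TM/X$. Fix:
\begin{itemize}
\item a time $T$ in which $\phi$ expands all vectors of $C$ forwards, and all vectors outside $C$ backwards, by a factor of more than $10$;
\item a Birkhoff section with boundary $\Gamma$, dual class $u$ and form $\theta$ as in (B1);
\item a closed orbit $o$ in the component of $\widetilde M$ containing $\widetilde c$, and an orbit homoclinic to $o$.
\end{itemize}
After squeezing $\rho$, we may perturb $A$ through null annuli and shrink it about $c$. Strands of $c$ joined by an orbit segment are transverse in projection. So we can arrange that no orbit segment of length $T+1$ meets $c$ three times. Passing to a nearby horizontal circle, we also arrange that $A$ misses $\Gamma$ and the projection of a neighborhood $\mathcal N$ of $o$ and its homoclinic orbit.

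Fix a bump function $\sigma:[-1,1]\to[0,1]$ equal to $1$ near $0$. Let $\phi_\delta$ be obtained by regluing along $A\setminus c$ with the shift $\operatorname{sign}(y)\delta\sigma(y)$. Its orbits stop when they hit $c$. A \textbf{chord} is an orbit segment of $\phi_\delta$ that lifts to a path from $\widetilde c$ to $\widetilde c$.

\begin{lemma} \label{lem:chord}
If $\delta$ is small enough, every subarc $I$ of $c$ is joined to itself by a chord.
\end{lemma}

\begin{proof}
We begin with the growth argument from the theory of billiards. There is $\ell_0>0$ such that, for all small $\delta$, an arc of length at most $\ell_0$ tangent to $C$ passes near $c$ at most twice in time $T$. Each passage cuts each piece at most once, so there are at most four pieces. One of them is at least twice as long as the original arc. Iterating, some subarc of $I$ flows, without meeting $c$, to an arc of length $\ell_0$ whose tangents lie uniformly inside $C$.

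We claim that for small $\delta$, any such arc has an interior point whose forward orbit misses $c$ and converges to $o$ in $\widetilde M$. Otherwise take counterexamples with $\delta\to0$, placed in small transverse discs. A subsequence converges to a Lipschitz arc $U$ transverse to the stable foliation of $\phi$. The stable leaf of $o$ is dense, so part of $U$ flows in finite time to an arc $U'$ crossing the local stable leaf of $o$. Thanks to the homoclinic orbit, $U'$ contains infinitely many points that converge to $o$ within $\mathcal N$. By transversality, only finitely many points hit $c$ on the way from $U$ to $U'$. So $U$ has a point as required. This persists for nearby arcs and small $\delta$, a contradiction.

Thus $I$ flows forwards across the local stable leaf of $o$, avoiding $c$. Symmetrically, it flows backwards across the local unstable leaf. The inclination lemma at $o$ gives the chord.
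\end{proof}

\subsection{Three families of closed orbits}

Let $K=\max_A|\theta(\partial_x)|$. The integral of $\theta$ between successive visits of an orbit to $A$ has a positive lower bound. Take $\delta$ so small that this bound exceeds $3K\delta$, and take an integer $m\ge\max(2/\delta,K)$. For $i\in\Z/m$, choose a chord from $(s_i,0)$ to $(t_i,0)$, where $s_i$ and $t_i$ are within $1/(10m)$ of $i/m$. We extend the notation to $i\in\Z$ by $s_{i+m}=s_i+1$ and $t_{i+m}=t_i+1$.

Let $q:[-1,1]\to[-\delta,n+\delta]$ be a smooth increasing surjection, flat at the ends and with $q'>0$ inside. For small $\eta>0$, we replace $\rho$ by
\[
\rho(y)=\begin{cases}-\delta\sigma(y)&y\le-\eta,\\ q(y/\eta)&|y|\le\eta,\\ n+\delta\sigma(y)&y\ge\eta.\end{cases}
\]
This is allowed because \eqref{eq:glue} holds along the linear path to the old function, squeezed into $[-\eta,\eta]$. Indeed, where the value is within $2\delta$ of $\Z$ it holds since $\delta$ is small, and elsewhere the derivative has order $1/\eta$. We call $\{|y|\le\eta\}$ the \textbf{steep zone}. For small $\eta$ the interiors of the chords miss it.

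The flow along a chord takes $\partial_x$ into the interior of the cone. So nearby orbit segments are parametrized by their departure and arrival heights $y,y'$. If both heights lie in the steep zone, the $x$-coordinates of the endpoints are $s_i+O(\eta)$ and $t_i+O(\eta)$. Taking the values of $\rho$ as unknowns, the contraction principle gives the following closed orbits of $\phi_\rho$:
\begin{itemize}
\item $b_i$, which follows chord $i$ and closes up with $\rho=s_i-t_i+O(\eta)$;
\item $b_i'$, which follows chord $i$ and closes up with $\rho=n+s_i-t_i+O(\eta)$;
\item $\gamma$, which follows every chord, passing from chord $i$ to chord $i-1$ with $\rho=s_{i-1}-t_i+O(\eta)$.
\end{itemize}

Choose $\rho^*$ equal to $\rho$ where $\rho\le\delta$, equal to $\rho-n$ where $\rho\ge n-\delta$, and with $|\rho^*|\le2\delta$. Then $M^*=M_{\rho^*}$ is identified with $M$, and $M_\rho$ is obtained from it by Dehn surgery on the circle $c^*=\{\rho=n/2\}$. The curves $\gamma,b_i,b_i'$ are also closed orbits in $M^*$. By the choice of $\delta$, the integer $T_i=u(b_i)$ is positive.

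\begin{lemma} \label{lem:fill}
There are Dehn surgeries on $\gamma$, the $b_i$ and the $b_i'$ that turn $M_\rho$ into $M^*$, and whose slopes meet each of the two stable half-leaves once.
\end{lemma}

\begin{proof}
Near the union of $c$ and the chords, define a function $z$ that equals $y$ near $c$ and interpolates linearly from $y$ to $y'$ along each chord. Its levels give a product structure $H=\Sigma\times[-\eta,\eta]\subset M^*$, where $\Sigma$ is an annulus with $m$ bands attached. The links $\gamma$, $\bigcup b_i$, $c^*$ and $\bigcup b_i'$ lie in four disjoint slabs, in this order, and project to embedded curves in $\Sigma$.

Since chords join $\widetilde c$ to itself, they preserve each of the four sectors between the null lines. Hence $\Sigma$ is orientable, and $dy$ and $dy'$ have the same sign on a stable vector. The stable leaves of our orbits are therefore transverse to the levels, and define the same framings as the levels do. The surgery slope on $c^*$ meets its level framing once.

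The orbits $b_i$ and $b_i'$ cobound a vertical annulus $R_i\subset H$, which meets $c^*$ once. Twist along each $R_i$, in the direction that splices a positive copy of $b_i$ into a path crossing $R_i$ with decreasing $x$. This is a homeomorphism after surgeries with coefficients $\pm1$ on $b_i$ and $b_i'$. It takes $c^*$, oriented by decreasing $x$, to a curve that runs over band $i$, then band $i-1$, and so on. This curve is parallel to $\gamma$ in $H$. Twisting $n$ times along the annulus between them shows that the opposite surgery on $\gamma$ cancels the surgery on $c^*$.
\end{proof}

\subsection{Positivity}

The homeomorphism in Lemma \ref{lem:fill} is the identity outside $H$. It pulls $u$ back to a class $u'$ on the complement in $M_\rho$ of $\Gamma$ and the new orbits. We show that $u'$ satisfies (B1).

Along chord $i$, the orbits $\gamma,b_i,b_i'$ give three points in the $(y,y')$-plane. Join them in order by straight segments. The corresponding orbit segments sweep out a band $E_i$ from $\gamma$ to $b_i$, and a band $E_i'$ from $b_i$ to $b_i'$. Loops that avoid these bands and the steep zone can be pushed off $H$, so $u'=u$ on them.

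It follows that $u'$ is computed by integrating $\theta$, adding a constant at each crossing of a band, and adding a jump $J$ at each crossing of $A$. Write $x'=x+\rho(y)$. Then $J-\int_x^{x'}\theta$ is locally constant away from the ends of the bands, the integral being taken along a horizontal circle. Below the steep zone $J=\int_x^{x'}\theta$, and above it $J=\int_x^{x'-n}\theta$. Orbits do not cross the bands, so we only need a lower bound on $J$.

Use $(x,x')$ as coordinates on the universal cover of the steep zone. As $\eta\to0$, the ends of the bands converge in $C^1$ to segments parallel to the axes, and we suppress the $O(\eta)$ errors. The ends of the $E_i$ form a staircase with corners $(t_i,s_{i-1})$ and $(t_i,s_i)$. The two ends of $E_i'$ run from $(t_i,s_i+n)$ to the staircase. Above the staircase, they cut off the corner
\[
Q_i=\{x>t_i,\ x'-n<s_i\}.
\]
Near the tip of $Q_i$, its orbits cross $R_i$ with decreasing $x$. A meridian of $b_i'$ oriented in this way has $u'$-value $T_i$, by our choice of twist. So $J$ increases by $T_i$ on entering $Q_i$.

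Below the staircase, $J=\int_x^{x'}\theta\ge-K\delta$. Above it,
\[
J=\int_x^{x'-n}\theta+\sum_{i:\,(x,x')\in Q_i}T_i .
\]
Put $d=n-\rho\ge-\delta$. The sum has at least $md-2$ terms, each at least $1$. Since $m\ge K$ and $m\ge2/\delta$,
\[
J\ge-K|d|+\max(0,md-2)\ge-K\delta .
\]
By the choice of $\delta$, the integral of $u'$ grows at a uniform linear rate along generic orbit segments. By continuity this holds along all orbit segments in the blow-up.

Hence $u'$ is dual to a cross-section. Its boundary slopes on the new orbits are those of Lemma \ref{lem:fill}, since $u'$ vanishes on them. By (B2) the corresponding punctures have two prongs. Filling them in gives a pseudo-Anosov map with mapping torus $M\setminus\Gamma$ and fiber class $u$. By (B3) it is conjugate to the return map of $\phi$. This proves Theorem \ref{thm:twist}. \qed

\parthead{Part 2. The classification}

\section{Homotopies of framed flows} \label{sec:homotopy}

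This section proves the following proposition.

\begin{prop} \label{prop:homotopy}
Let $\phi_0$ and $\phi_1$ be good framed flows. Suppose $\phi_0$ is homotopic, through framed flows, to one that is good near a finite collection of disjoint null annuli. Suppose that twisting along these annuli by steep functions, with cones as in Lemma \ref{lem:glue}, gives a framed flow homotopic to $\phi_1$. Then $\phi_0\sim\phi_1$.
\end{prop}

\subsection{Patched flows}

\begin{defn}
A \textbf{patch} is a flow box $[-2,2]^2\times[0,1]$, with coordinates $(x,y,t)$ and $X$ a positive multiple of $\partial_t$, whose null lines $\ell,\ell'$ satisfy:
\begin{itemize}
\item $|dy/dx|<1/10$ on $\ell$, and $|dx/dy|<1/10$ on $\ell'$;
\item $\ell$ is good everywhere, and $\ell'$ is good outside $(-1,1)^2\times(0,1)$.
\end{itemize}
A \textbf{patched flow} is a framed flow that is good outside finitely many given disjoint patches. It is \textbf{accessible} if every null arc crossing a patch from $x=-2$ to $x=2$ along $\ell$ extends to a closed null curve that otherwise misses the patches.
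\end{defn}

\begin{constr}
Take an accessible patched flow, and choose three heights $t\in(0,1)$ in each patch. On each of these slices, the leaves of $\ell$ starting at $x=-2$, $|y|\le3/2$ cross the slice and cover a neighborhood of $[-1,1]^2$. Since $\ell$ is good, the three foliations are pairwise transverse in projection.

Cut these regions along finitely many leaves into narrow strips, so that no vertical segment meets three cuts. Trim the strips slightly to make them disjoint. The projections of their interiors still cover $[-1,1]^2$. Extend the middle leaf of each strip to a closed null curve, using accessibility, and perturb these curves to form a link.

Place each strip and its curve in a transverse annulus with coordinates $(x,w)$. We take the curve to be $w=0$, and the leaves of the strip to be $w=w_0$ for $|w_0|\le w_1$. Let $\chi(x)$ be a fixed bump function supported in $(-2,2)$ and equal to $1$ on $[-1,1]$. The circles
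\[
w=w_0\bigl(\epsilon+(1-\epsilon)\chi(x)\bigr),\qquad |w_0|\le w_1,
\]
are nearly null when the strips are narrow and $\epsilon$ is small. Slide them to form a null annulus. This does not move the part $|x|\le1$ of the strip.

We take the strips so narrow, and then $\epsilon$ so small, that these annuli are disjoint and stay within height $1/100$ of their slices inside the patches. We call the collection a \textbf{completion}. As $\epsilon\to0$, it shrinks to the link together with a compact subset of the interior of the patches.
\end{constr}

Call $\rho$ \textbf{$\kappa$-strong} if it is $\kappa$-steep and $\rho'\ge\kappa$ on $[-1+1/\kappa,1-1/\kappa]$.

\begin{lemma} \label{lem:class}
Twisting along a completion by sufficiently strong functions gives an Anosov flow. Its almost equivalence class depends only on the accessible patched flow.
\end{lemma}

\begin{proof}
In a patch, a vertical segment over $[-1,1]^2$ crosses the interior of some annulus. Along nearby segments we can replace the slope of $\ell'$ by one that is strictly monotone in the good direction, apart from a jump at that annulus. We keep it in $(-1/10,1/10)$ and unchanged near the top and bottom. A partition of unity in $(x,y)$ then gives a cone field that is good off the annuli, with $\ell$ unchanged. For large $\kappa$, all $\kappa$-strong functions satisfy \eqref{eq:glue}. So the twisted flow is Anosov, and by structural stability it does not depend on $\epsilon$ when the functions are strong enough.

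Let $\rho_1,\rho_2$ be two $\kappa$-strong functions on one annulus. In $\rho_1+\rho_2$, squeeze $\rho_2$ into a small neighborhood of $y=1$. This preserves \eqref{eq:glue}, and results in a twist of $\phi_{\rho_1}$ along a null annulus. By Theorem \ref{thm:twist} and symmetry, $\phi_{\rho_1}\sim\phi_{\rho_1+\rho_2}\sim\phi_{\rho_2}$.

Suppose two completions are disjoint. The annuli of either one are null annuli in the good flow obtained from the other. By Theorem \ref{thm:twist}, both give the same class as their union.

Given two arbitrary completions, choose a third whose heights differ from theirs by more than $2/100$, and whose link is disjoint from their links. For small values of $\epsilon$ it is disjoint from both.
\end{proof}

We call this the \textbf{class} of the patched flow. It is locally constant in a smooth family of accessible patched flows, since completions persist by the sliding principle. It is also unchanged if we forget a patch in which both lines are good, since Theorem \ref{thm:twist} lets us omit the annuli of that patch.

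\subsection{Preparing the homotopy}

Parametrize the two homotopies of Proposition \ref{prop:homotopy} by $s\in[0,\frac12]$ and $s\in[\frac12,1]$, and make them constant near their ends. At $s=\frac12$, the two framed flows agree outside a union $V$ of closed flow boxes around the annuli, and both are good near $V$. Off $V\times\{\frac12\}$, the family is a $4$-manifold with a vector field $X$.

\begin{lemma} \label{lem:reach}
We can change the cones, away from $s=0,1$ and $V\times\{\frac12\}$, so that the following hold for every $s$.
\begin{enumerate}
\item The framed flow is good at some point.
\item Every point of $\widetilde M$ is joined by null paths, both forwards and backwards, to every nonempty open subset of its component.
\end{enumerate}
At $s=\frac12$, both statements hold in the complement of $V$.
\end{lemma}

\begin{proof}
Near $s=0,1$ the field $X$ is transitive Anosov, and (2) holds for any cone field. Indeed, a short null arc crosses an interval of stable or of unstable leaves. One of these contains a closed orbit through the given open set, and we can follow the flow to it.

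Let $Z$ be the compact set obtained by removing smaller neighborhoods of $s=0,1$ and, for $s$ near $\frac12$, open flow boxes slightly larger than $V$. Choose a section $w$ of the orientation line bundle, supported near $Z$, such that $Xw,\dots,X^5w$ have no common zero on $Z$. This is a generic condition. Rotate the cones through the angle $Nw$, using an auxiliary metric. For large $N$, every point of $Z$ lies on a short orbit segment along which the null rays make more than a full turn.

Near such a segment, concatenations of null paths and orbit segments can move in every transverse direction. So each point of the segment reaches, and is reached from, a whole neighborhood. Points in the removed boxes flow to $Z$, and those outside $V$ do so in one direction without meeting $V$. Now (2) follows by connectedness.

Finally, (1) can be arranged by a $C^0$-small change of the cones in finitely many disjoint boxes. This preserves the full turns.
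\end{proof}

\begin{lemma} \label{lem:patch}
After a further change of the cones, there are finitely many disjoint closed $4$-dimensional flow boxes whose slices make each framed flow an accessible patched flow. The boxes and the change avoid $s=0,1$ and $V\times\{\frac12\}$. At $s=\frac12$, the closing curves can be chosen to avoid $V$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:reach}(1), we can cover $[0,1]$ by finitely many closed intervals, each with a fixed hub in every component of $\widetilde M$. We include $\{\frac12\}$ as one of the intervals, and work outside $V$ there. Let $K_0$ be the compact set where some null line is not good. Choose compact neighborhoods $K_0\Subset K_1\Subset K_2$ that avoid the hubs, $s=0,1$ and $V\times\{\frac12\}$.

By Lemma \ref{lem:reach}(2) and compactness, finitely many functions $v$ in \eqref{eq:control} suffice to steer every point over $K_2$ forwards into $U^-$ and backwards into $U^+$, with a uniform margin.

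\emph{Changing the cones.} Let $h$ be a function on the double cover formed by the null lines, supported over $K_2$. Turn each null line away from the cone through the angle $h$. There are $\kappa,\epsilon>0$ such that, if $|h|\le\epsilon$, the new line is good wherever $Xh\ge\kappa$, and also wherever $Xh\ge0$ outside $K_1$. We are free to decrease $\epsilon$.

Cover the preimage of $K_1$ by the lower halves of finitely many flow boxes of length less than $\epsilon/\kappa$, each embedding in $K_2$. Take them so small that the slope conditions for a patch hold with room to spare, the tautological line being $\ell'$. Choose functions $\varphi_j\ge0$ supported in these lower halves, with sum at most $1$ everywhere and equal to $1$ over $K_1$. Subdividing in the transverse coordinates $(x,y,s)$, we may assume that each $\varphi_j$ is supported inside a column over a cube of side $\delta$, these cubes having bounded overlap.

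Double the width of each column, and choose a block of height $\delta$ in its upper half. For any given $L$, if $\delta$ is small, the blocks can be chosen so that their images downstairs are at pairwise distance at least $L\delta$. Indeed, the number of columns passing within $L\delta$ of a given one is bounded independently of $\delta$. So if we choose blocks one at a time, only a set of heights of measure $O(\delta)$ is excluded.

Let $\psi_j(t)$ drop from $1$ to $0$ inside the $j$th block, and put
\[
h=\kappa\sum_j\psi_j\int_0^t\varphi_j\,dt .
\]
Then $0\le h\le\epsilon$, and $Xh=\kappa\sum\varphi_j$ off the blocks. Hence the slices of the blocks are patches, and the flows are good outside them.

\emph{Accessibility.} Start from a point where $\ell$ exits a patch, and solve \eqref{eq:control} with the chosen function $v$ and the new null field. In the coordinates of a block, one of $x,y$ changes at a definite rate. So the path stays over the block for time $O(\delta)$, and changes height by $O(\delta)$ meanwhile. Whenever it is about to pass this close to a block, we first move it along the flow by $O(\delta)$, so that it clears the block.

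For large $L$ these detours meet no other block, and they are separated by times at least a constant multiple of $L\delta$. Their total length is $O(1/L+\delta)$. Gronwall's inequality, applied with the Lipschitz constant of the old equation, shows that the endpoint moves by $O(\epsilon)+O(1/L+\delta)$. Choosing $\epsilon$, the flow boxes, $L$ and $\delta$ in this order, the path still ends in $U^-$, also after smoothing.

In the same way, the entrance point is reached from $U^+$. We close up the curve in the hub.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:homotopy}]
The class of the patched flow is constant on each half of $[0,1]$. At $s=0,1$ there are no patches, so it is the class of $\phi_0$ and $\phi_1$ respectively. At $s=\frac12$, choose a completion disjoint from $V$. It serves for both framed flows. The two resulting Anosov flows differ by twists along the null annuli in $V$, so Theorem \ref{thm:twist} applies.
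\end{proof}

\section{Bordism} \label{sec:bordism}

Let $G\le\{\pm1\}^2$. A principal $G$-bundle determines line bundles $L^s,L^u$. Let $\Omega_n^G$ be the bordism group of closed $n$-manifolds $N$ with a principal $G$-bundle and a spin structure on $TN-L^s-L^u$.

A \textbf{$G$-framing} of a $3$-manifold is a principal $G$-bundle together with an isomorphism $TM\cong\R\oplus L^s\oplus L^u$. A framed flow determines one, using $X$ and the axes of $C$ and its complement. In particular a good framed flow with holonomy group $G$ gives a class in $\Omega_3^G$.

\begin{prop} \label{prop:bordism}
Two good framed flows with holonomy group $G$ and the same class in $\Omega_3^G$ are almost equivalent.
\end{prop}

\begin{proof}
Let $F_0,F_1$ be the $G$-framings of $M_0,M_1$, and let $W$ be a connected bordism, with no $0$- or $4$-handles. Since $\pi_1(M_0)\to G$ is onto, the core of each $1$-handle closes up to a circle with trivial holonomy. Spin surgery on this circle trades the $1$-handle for a $2$-handle. Doing the same from the other side, we may assume that $W$ has only $2$-handles.

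Each attaching circle has trivial holonomy, and the spin structure extends over its handle. This means that if we change the attaching framing by $\pm1$ and add the tangent vector, we get a frame homotopic to $F_0$ along the circle. So near each circle we can homotope $F_0$ to the good model on $\R/\Z\times\R^2$ given by
\[
X=\partial_t,\qquad C\text{ spanned by }\partial_x-t\partial_y\text{ and }\partial_y-t\partial_x .
\]
We can do this so that a twist with $n=1$ along the null annulus $t=0$ performs the required surgery. Either sign is available, according to the handedness of the coordinates.

The twists produce a $G$-framing $F'$ of $M_1$. It induces the same spin structure as $F_1$ off a link, hence everywhere. Since $\pi_2(SO(3))=0$, the two framings differ up to homotopy by an element of $\pi_3(SO(3))=\Z$ supported in a ball.

We remove this difference by further twists. In a standard contact ball, take a Hopf link of Legendrian unknots with $tb=-1$ and rotation number $0$. Let $X$ be the Reeb field, and trivialize the contact planes so that the first vector is tangent to the link. Near the link this is homotopic to our model. Twists of the appropriate handedness change the homotopy class of $X$ as contact $(+1)$-surgeries do, as one sees by placing the link on pages of an open book. Smoothly these are $0$-surgeries, which return a ball. By \cite[Corollary 3.6]{DGS04}, the resulting plane field on $S^3$ has
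\[
d_3=\tfrac14(c_1^2-3\sigma-2\chi)+2=\tfrac14(0-0-6)+2=\tfrac12,
\]
whereas the standard one has $d_3=-\frac12$. So the framing changes by a generator of $\pi_3(S^2)\cong\pi_3(SO(3))$. The mirror image changes it by the opposite generator. Adding such links, we may assume that $F'$ is homotopic to $F_1$.

It remains to make the intermediate vector fields volume preserving. Such fields correspond to closed nowhere zero $2$-forms, twisted by the orientation bundle. For closed $\omega$, the relation $\omega+d\alpha\ne0$ on twisted $1$-forms $\alpha$ is open. It is also ample, since in each principal subspace its complement has codimension at least two. Gromov's theorem states that open ample relations satisfy the relative and parametric $h$-principle \cite[Chapter 18]{EM02}; this application of it is due to McDuff.

We use it first, with $\omega=0$, to extend the models near the link over $M_0$. We then use it on each of the two homotopies, with $\omega$ interpolating linearly between the ends. The cone fields are carried along by homotopy lifting. Proposition \ref{prop:homotopy} now applies.
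\end{proof}

If exactly one of $L^s,L^u$ is trivial, then $\Omega_n^G=\Omega_n^\Pin$. We recall from \cite{KT90} that
\[
\Omega_2^\Spin=\Z/2,\qquad\Omega_3^\Spin=0,\qquad\Omega_n^\Pin=\Z/2,\ 0,\ \Z/2,\ \Z/2\quad(n=0,1,2,3).
\]
The group $\Omega_2^\Spin$ is detected by the Arf invariant, and generated by the torus with its flat framing. The group $\Omega_3^\Pin$ is detected by the Arf invariant of the induced spin structure on a surface dual to $w_1$.

\begin{lemma} \label{lem:groups}
We have $\Omega_3^G=0$ if $G\le\{\pm(1,1)\}$, and $|\Omega_3^G|\le2$ otherwise.
\end{lemma}

\begin{proof}
Only $G=\{\pm(1,1)\}$ and $G=\{\pm1\}^2$ remain. We use the Gysin sequence of $L^s$, whose maps take the zero set of a section of $L^s$ and the double cover defined by $L^s$. Let $K$ be the flat Klein bottle, with the $\Pin$ structure given by its flat splitting $TK=\R\oplus\det TK$.

In the first case the sequence reads
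\[
\Omega_3^\Spin\to\Omega_3^G\to\Omega_2^\Pin\to\Omega_2^\Spin .
\]
The last map sends $K$ to the flat torus. So it is injective, $K$ is a generator, and $\Omega_3^G=0$.

In the second case it reads
\[
\Omega_3^\Pin(B\Z/2)\to\Omega_3^\Pin\to\Omega_3^G\to\Omega_2^\Pin(B\Z/2)\to\Omega_2^\Pin .
\]
The manifold $K\times S^1$ generates $\Omega_3^\Pin$, because its $w_1$ is dual to a flat torus. Since $K$ double covers itself, the first and last maps are onto. The Atiyah--Hirzebruch spectral sequence gives $|\Omega_2^\Pin(B\Z/2)|\le4$. Hence $|\Omega_3^G|\le2$.
\end{proof}

\section{Proof of Theorem \ref{thm:eight}} \label{sec:eight}

By Lemma \ref{lem:model}, Proposition \ref{prop:bordism} and Lemma \ref{lem:groups}, each row of the table has at most the stated number of classes. We now separate the classes and compute the genera.

\subsection{Two invariants}

If exactly one of $E^s,E^u$ is orientable, let $\beta(\phi)\in\Omega_3^\Pin=\Z/2$ be the class of the Anosov splitting. Changing $\Pin$ structures by $w_1$ is an automorphism of this group, so it does not affect $\beta$.

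\begin{lemma} \label{lem:beta}
The number $\beta$ is an invariant of almost equivalence. If $\phi$ has a genus one section, then $\beta(\phi)=1$.
\end{lemma}

\begin{proof}
After removing enough orbits, two almost equivalent flows become the same pseudo-Anosov suspension, on a manifold $N$. Let $\widehat N$ be its orientation cover. Closed orbits generate $H_1(\widehat N;\Z/2)$, by the closing lemma and transitivity on connected double covers. Along a closed orbit, both framings of $\widehat N$ are given by the tangent vector and the stable leaf. So the two spin structures on $\widehat N$ agree, and the two $\Pin$ structures on $N$ agree up to $w_1$.

The difference of the values of $\beta$ is therefore represented by manifolds obtained by gluing two solid tori or two solid Klein bottles. In these, $w_1$ is dual to the empty surface or to a sphere. So the difference is zero.

On a genus one section, the return map has an orientable foliation, hence no $1$-prongs. By Poincar\'e--Hopf it has no singularities, so it is linear with determinant $-1$. In its suspension, $w_1$ is dual to the flat torus.
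\end{proof}

\begin{lemma} \label{lem:parity}
If $M$ is non-orientable, the genera of all orientable Birkhoff sections of a given Anosov flow have the same parity.
\end{lemma}

\begin{proof}
Blow up the boundaries of two such sections. We get cross-sections $S,S'$ of a manifold $N$ bounded by tori. Their classes both reduce to $w_1(N)$, so they have the form $u$ and $u+2v$. On each boundary torus $T$ we have $u|_T=2a_T$. Put $I=\sum_Ta_T\cdot v|_T \bmod 2$. Let $F$ be a cooriented surface dual to $v$, with as few boundary components as possible. Bars will denote capped off surfaces.

The Euler characteristic of a cross-section is given by the twisted Euler class of $TN/X$, relative to the normal of $\partial N$. Modulo $2$ this is a relative second Stiefel--Whitney class of $TN$, whose value on $F$ is $\chi(F)$. So
\[
\chi(S')-\chi(S)\equiv2\chi(F)\pmod4 .
\]
The number of boundary components on $T$ is the divisibility of the class there. Since $\gcd(x,y)\equiv x+y+xy\pmod 2$, we get
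\[
|\partial S'|-|\partial S|\equiv2|\partial F|+2I\pmod4 .
\]
Finally, $u|_F$ is an integral lift of $w_1(F)$. So $\chi(\overline F)\equiv Sq^1w_1[\overline F]\equiv\frac12u(\partial F)\equiv I\pmod2$. Adding up gives $\chi(\overline{S'})\equiv\chi(\overline S)\pmod4$.
\end{proof}

\subsection{Examples of genus zero and one}

By Lemma \ref{lem:model}, it suffices to give maps of Anosov type. Hyperbolic toral automorphisms, with the four choices of signs for the eigenvalues, give a genus one section in each of the first four rows. Genus zero is excluded in the first row by Poincar\'e--Hopf, and for these examples in the third and fourth rows by Lemma \ref{lem:parity}.

The matrix $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ acts on the sphere $T^2/{\pm1}$ with four $1$-prongs. This gives genus zero in the second row.

For the last row, let $A=\left(\begin{smallmatrix}3&2\\2&1\end{smallmatrix}\right)$, and let $f$ be the map of $T^2/{\pm1}$ induced by $x\mapsto Ax+(\frac12,0)$. It reverses orientation and exchanges the four $1$-prongs in pairs. So it is of Anosov type, and gives genus zero.

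Since $\det(A^4+1)>4$, there is a point $x\in T^2$ with $A^4x=-x\ne x$. Its image has period four under $f$, and $f^4$ exchanges its two stable prongs. Lift $f$ to the torus that double covers the sphere, branched along this orbit. The branch points form one orbit, of even period, with a single stable half-leaf. The $1$-prongs still have even periods. So the lift is of Anosov type, and gives genus one in the last row.

By Lemma \ref{lem:parity} these two flows are inequivalent. The first has no section of genus one, and the second has none of genus zero.

\subsection{Examples of genus three}

Put $R=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $L=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. We use the quaternion origami $S$ of \cite{HS08}. It consists of unit squares indexed by $g\in Q_8$, with $gi$ to the right of $g$ and $gj$ above it. It has genus three and four vertices of angle $4\pi$. The lower left corners of $g$ and $-g$ lie at the same vertex.

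The kernel of $F_2\to Q_8$ is characteristic, so every element of $GL_2(\Z)$ lifts to $S$. The lifts of a nonnegative matrix permute the lower left corners by $g\mapsto h\alpha(g)$. Here $h\in Q_8$ is arbitrary, and $\alpha$ is an automorphism inducing the matrix modulo $2$ on $Q_8/{\pm1}$. Thus $\alpha$ is inner for $A$. For $R^2$ and $L^2$ it is conjugation by $i$ and by $j$.

Multiplying $A$ by $R^2$ and $L^2$ as needed, we obtain affine maps $f_1,f_2$, with positive matrices of determinant $-1$, that act on the corners by
\[
f_1:g\mapsto ig,\qquad f_2:g\mapsto gi .
\]
Both exchange the vertex $\pm1$ with $\pm i$, and $\pm j$ with $\pm k$. Their squares rotate each vertex through $2\pi$. So both maps are of Anosov type, with only $E^u$ orientable.

\begin{lemma}
The Anosov flows associated to $f_1$ and $f_2$ have different values of $\beta$.
\end{lemma}

\begin{proof}
Remove discs around the vertices of $S$. Attach two tubes following the singular orbits of $f_\nu$, one from $\pm1$ to $\pm i$ and one from $\pm j$ to $\pm k$. This gives a closed surface $F_\nu$, lying where Lemma \ref{lem:model} leaves the suspension unchanged. It is dual to $w_1$ off the singular orbits, and hence also in the closed manifold.

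The two derivatives are homotopic through positive matrices of negative determinant. The maps agree on the corners at $\pm1$, and differ by a sign on those at $\pm j$. So $F_2$, with its spin structure, is obtained from $F_1$ by cutting along the circle $c$ around $\pm k$ and regluing by the rotation through $2\pi$, which preserves the flat framing.

Each passage of a curve through $c$ thereby gains one full turn relative to that framing. So the quadratic form $q$ changes by the intersection number with $c$, and its Arf invariant changes by $q(c)$. The winding number of $c$ is $2$, so $q(c)=2+1=1$ in $\Z/2$.
\end{proof}

One of the two flows thus has $\beta=0$. It has a section of genus three, none of genus one by Lemma \ref{lem:beta}, and none of even genus by Lemma \ref{lem:parity}. This gives the second class in the fourth row, and reversing time gives the second class in the third row. All eight classes are now accounted for, which proves Theorem \ref{thm:eight}. \qed

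\parthead{Part 3. Embedded sections}

\section{Proof of Theorem \ref{thm:embedded}}

Let $\phi$ be a transitive Anosov flow with $E^s$ and $E^u$ orientable. A \textbf{presentation over $W\in SL_2(\Z)$} is an almost equivalence between $\phi$ and the suspension of $W$. At each closed orbit, the meridian for $\phi$ equals the meridian for the suspension plus $k$ times the stable longitude. We call $k$ the \textbf{coefficient}, and call the orbit \textbf{active} if $k\ne0$.

The fiber gives a genus one section of $\phi$. It is embedded if every active orbit has period one and coefficient $\pm1$. Put $B=RL$. By Theorem \ref{thm:eight}, $\phi$ has a presentation over $B^N$ for every $N\ge1$.

\subsection{The rhombus move}

Let $e_1,e_2$ be the standard basis of $\Z^2$. By the rectangle spanned by a segment, we mean the one with that diagonal and with sides along the eigendirections.

\begin{lemma} \label{lem:rhombus}
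Let $W$ be a sufficiently long positive word in $R$ and $L$, in which no letter occurs three times in a row cyclically. Let $z_0$ be a fixed point, let $e\in\{e_1,e_2\}$, and let $Q$ be the rectangle spanned by the segment from $z_0$ to the fixed point $z_1=z_0+(W-1)^{-1}e$. Then a presentation over $W$ can be changed into one over $RW$ if $e=e_1$, or over $LW$ if $e=e_2$, so that:
\begin{enumerate}
\item No period increases, and the period of every non-fixed orbit meeting $Q$ decreases.
\item Coefficients change only at $z_0$, $z_1$ and one orbit of period two, which becomes fixed. Each changes by $\pm1$, and the sign at $z_0$ is opposite for $e_1$ and $e_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use eigencoordinates with $Q=[0,1]^2$, $z_0=(0,0)$ and $z_1=(1,1)$. Let $W_0(x,y)=(\lambda x,y/\lambda)$ and $W_1=W_0-e$ be the lifts of $W$ fixing $z_0$ and $z_1$. Let $\Lambda=(W-1)^{-1}\Z^2$ be the lattice of lifted fixed points.

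In the standard coordinates, the eigendirections have slopes of opposite signs. So the rectangle spanned by $e$ contains no other integer points, and $Q\cap\Lambda=\{z_0,z_1\}$. These slopes also have bounded partial quotients. So nonzero vectors of $\Lambda$ satisfy $|xy|\ge c_0$, for an absolute constant $c_0>0$. For long words we have $c_0\lambda>c_0|\det(W-1)|>1$. In particular $Q$ embeds in the torus.

We claim that if a lift $W'$ maps $Q$ to a rectangle meeting the interior of $Q$, then $W'$ is $W_0$ or $W_1$. Write $W'z_0=(x_0,y_0)\in\Lambda$. If $x_0>0$, this point either lies in $Q\setminus\{z_0,z_1\}$ or has $|x_0y_0|<1/\lambda$. If $x_0\le0$ and $y_0<0$, then $z_0$ is a third point of $\Lambda$ in $W'Q$. All of these are impossible. With the symmetric argument at $z_1$, this shows that $W'Q$ crosses $Q$ from side to side. So $W'$ has a fixed point in $Q$, which proves the claim.

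Let $a=(1,\lambda)/(\lambda+1)$ and $a'=(\lambda,1)/(\lambda+1)$. These form an orbit of period two. Let $P$ be the rhombus $z_0az_1a'$. Then $W$ maps the side $z_0a$ to $z_0a'$, and $z_1a'$ to $z_1a$. By the claim, $P$ and $WP$ have disjoint interiors.

Delete $P$ from the fiber, join these pairs of sides by bands along the flow, and tilt the bands to make them transverse. The result is a genus one Birkhoff section of the suspension, whose boundary runs once along each of the three orbits. It gives a new presentation satisfying (2). The signs at $z_0$ are opposite because $e_1$ and $e_2$ lie in adjacent quadrants of the eigendirections.

The new return map is $W^2$ on $W^{-1}P$ and $W$ elsewhere. Lift it by $W_0$ outside $W^{-1}P$. The continuous extensions to the two halves of $W_0^{-1}P$ are $W_0^2$ and $W_1W_0$. They differ by $e$ along the diagonal $W_0^{-1}(aa')$, which is a loop of class $\pm W^{-1}e$ in the new torus. So the action on homology is $v\mapsto Wv\pm\det(e,Wv)e$. The number of fixed points has increased, hence so has the trace. This determines the sign, and gives $RW$ or $LW$.

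For (1), it remains to show that a periodic orbit meeting $Q$ meets $P$. The set $Q\setminus P$ is the union of the wedges
\[
Y_0=Q\cap\{y<x/\lambda\},\qquad Y_1=Q\cap\{1-y<(1-x)/\lambda\}
\]
and their mirror images in the diagonal. Suppose a periodic orbit misses $P$ and meets $Y_0\cup Y_1$; the other case follows by reversing time. The sets $W_i^{-1}Y_i$ lie in $Q$ and miss both mirror images, so the whole orbit lies in $Y_0\cup Y_1$. It must visit both wedges, since the only periodic point of $W_i$ is $z_i$.

If $(x,y)\in Y_0$ follows a point of $Y_1$, then $x>\lambda y>1-1/\lambda$, so the next point cannot be in $Y_0$. By symmetry the orbit alternates between the wedges. It is therefore $\{a,a'\}\subset P$, a contradiction.
\end{proof}

When $W=B^N$, conjugating by $B$ gives moves for $Be_1$ and $Be_2$, with the same signs as for $e_1$ and $e_2$. After any of these moves the monodromy is conjugate to $B^NR$ or $LB^N$. A second move, based at any fixed point, then makes it conjugate to $B^{N+1}$. We call this a \textbf{restoring move}.

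\subsection{Reducing the periods}

Start with a presentation over $B^N$, with $N$ large. Triangles with sides $e_1$, $e_2$ and $Be_2=e_1+e_2$ tile the plane, and a triangle is covered by the rectangles spanned by its sides. Applying $(B^N-1)^{-1}$, we see that the available rectangles $Q$ cover the torus.

If some active orbit is not fixed, perform a move whose rectangle meets it, followed by a restoring move. Newly active orbits are fixed, so the sum of $(\text{period}-1)$ over the active orbits decreases. Eventually all active orbits are fixed, and further moves preserve this.

\subsection{Reducing the coefficients}

Let $G_N$ be the group of fixed points of $B^N$, and let $Z\subset G_N$ be the set of active ones. Write $B=\Phi^2$ with $\Phi=\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$. Then $\Phi^N-\Phi^{-N}$ is an integer multiple of $1$ or of $2\Phi-1$, so $G_N$ has exponent at most $\sqrt{5|G_N|}$. Also $|G_{N+1}|/|G_N|\to(3+\sqrt5)/2>2$.

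Each pair of moves adds at most six points to $Z$. After enough arbitrary moves, we may therefore assume that $|G_N|/(|Z|+1)^2$ is as large as we like, and remains so. We now show how to decrease the \textbf{excess} $\sum_Z(|k|-1)$ if it is positive.

Let $z\in Z$ have $|k|\ge2$. Choose $e\in\{e_1,e_2\}$ whose move changes coefficients in the direction that reduces $|k|$. We need to arrange that the other corner of the move is inactive.

Fix a pair of moves from $B^N$ to $B^{N+1}$ that involves six distinct orbits. Let $S\subset G_{N+1}$ consist of these six orbits and the image of $G_N$, so that $|G_N|\le|S|\le|G_{N+1}|/2$. Since $e,Be$ is a basis of $\Z^2$, its images $n_1,n_2$ under $(B^{N+1}-1)^{-1}$ generate $G_{N+1}$.

The average of $|(S+g)\setminus S|$ over $g\in G_{N+1}$ is at least $|S|/2$. Every $g$ is a sum of at most $2D$ generators, where $D$ is the exponent of $G_{N+1}$. So for some $i$, at least $|S|/(4D)$ points $y\in S$ have $y+n_i\notin S$. This number has order at least $\sqrt{|G_N|}$, so it exceeds $6|Z|+6$.

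We may precompose the fixed pair of moves with any translation in $G_N$. By the count above, some translation sends $z$ to such a point $y$ and keeps $Z$ off the six orbits. Perform the pair of moves in this position. The excess is unchanged, and $y+n_i$ is inactive.

Now perform the move with corners $y$ and $y+n_i$, and then a restoring move with both corners inactive. The orbits of period two involved are inactive as well. So the excess decreases by one.

When the excess reaches zero, every active orbit has period one and coefficient $\pm1$. This proves Theorem \ref{thm:embedded}. \qed

\end{document}
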